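# Uniform boundedness of preperiodic points and the dynamical Lang conjecture over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the function field form of the Morton–Silverman conjecture for all non-isotrivial rational maps of $\mathbb P^1$, in every characteristic. The bound depends only on the degree of the map and the gonality of the field. With the same uniformity we prove Silverman's dynamical Lang conjecture over function fields. Poonen's uniform boundedness conjecture for Drinfeld modules follows, in every rank.

## 1. Introduction

Let $k$ be an algebraically closed field and $K$ the function field of a curve over $k$. The *gonality* of $K$ is the least degree $[K:k(t)]$. Places are normalized by $v(K^\times)=\mathbb Z$.

Let $f\in K(z)$ have degree $d\ge2$ and canonical height $\hat h=\hat h_f$. A homogeneous lift $F$ of a rational map is *normalized* at $v$ if the least valuation of its coefficients is $0$. Let $\ell_v$ be the minimum of $v(\operatorname{Res}F)$ over normalized lifts of the $\mathrm{PGL}_2(K)$-conjugates of $f$. The degree of the minimal resultant is
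$$h=h(f)=\sum_v\ell_v .$$
A place is *bad* if $\ell_v>0$, and *good* otherwise. Let $s$ be the number of bad places, so $s\le h$.

**Theorem A.** *For $d\ge2$ and $D\ge1$ there is $N=N(d,D)$ with the following property. Let $k$ have any characteristic, let $K$ have gonality at most $D$, and let $f\in K(z)$ of degree $d$ not be $\mathrm{PGL}_2(K)$-conjugate to a map in $k(z)$. Then*
$$\#\{x\in\mathbb P^1(K):\hat h_f(x)\le h(f)/N\}<N .$$

**Corollary B (uniform boundedness).** *Let $k_0$ be any field and $[K:k_0(t)]\le D$. A non-isotrivial $f\in K(z)$ of degree $d\ge2$ has fewer than $N(d,D)$ preperiodic points in $\mathbb P^1(K)$.*

Here non-isotrivial means not conjugate over $\bar K$ to a map over $\bar k_0$. The corollary follows by extending the constants to $\bar k_0$.

**Corollary C (dynamical Lang conjecture).** *In Theorem A, every non-preperiodic $x\in\mathbb P^1(K)$ satisfies $\hat h_f(x)\ge h(f)/(Nd^{N-1})$.*

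Indeed, one of $x,f(x),\dots,f^{N-1}(x)$ has canonical height greater than $h(f)/N$. The height of $f$ in the moduli space, for a fixed affine embedding over $\mathbb Z$, is $O_d(h(f))$ [Y, §2]. So this is the function field form of [Si, Conjecture 4.98].

**Corollary D (Poonen's conjecture [Po]).** *Let $A$ be the ring of functions on a curve over $\mathbb F_q$ that are regular outside one closed point. The torsion submodule of a rank $r$ Drinfeld $A$-module over an extension $L$ of $\operatorname{Frac}A$ of degree at most $D$ has order bounded in terms of $A,r,D$.*

To see this, fix a nonconstant $a\in A$. Torsion points are preperiodic for the polynomial $\phi_a$, which has degree $q^{r\deg a}$. This polynomial is non-isotrivial, because its multiplier at $0$ is $a$. Apply Corollary B to $L/\mathbb F_q(a)$.

The constant $N$ is not made explicit, and we claim nothing over number fields.

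### Previous results

Corollary B is the function field analogue, on $\mathbb P^1$, of the conjecture of Morton and Silverman [MS]. It is stated as a conjecture in [DF] and [JX]. The best earlier results are the following.

- **One-parameter families.** Doyle and Poonen [DP] treated $z^d+c$, and Doyle and Faber [DF] treated further families. Ji and Xie [JX] treated every one-parameter family over $\mathbb C$, with a bound depending on the family.
- **Polynomials.** Looper [L1, L2] proved uniform boundedness and the Lang-type bound in characteristic $0$, assuming the $abcd$ conjecture. Her results are unconditional for certain unicritical polynomials.
- **Bounds depending on $s$.** Benedetto [Be2] proved a bound $O(s\log s)$ for polynomials. Yap [Y] extended it to small points of rational maps.
- **Algebraic groups.** The analogues for abelian varieties in characteristic $0$ are due to Looper and Yap [LY]; see also [HS, GG]. For Drinfeld modules, Poonen [Po] settled rank $1$, and there are partial results in rank $2$, for example [Sc, Ar].

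Theorem A is unconditional, independent of $s$ and of the characteristic, and uniform over the whole moduli space.

### Method

The starting point is Benedetto's trick [Be1], as refined by Faber [Fa]: trap the preperiodic points in a few small discs at the bad places, then apply the product formula. Applied to a difference $x-y$, this requires $x$ and $y$ to be close at all bad places at once, so the bound depends on $s$.

We apply the product formula instead to a determinant in many points $x_i$ and their derivatives $dx_i$. This determinant gains from trapping at each place separately, whichever points happen to share a disc. It therefore vanishes, and this forces the small points to satisfy a Riccati equation. A second determinant, with a Galois conjugate in place of the derivative, controls the genus of $K$.

Several other ideas are borrowed. Lemma 3 is a form of the energy estimates of Baker [Ba1] and Favre–Rivera-Letelier [FR]. Lemma 1 is an explicit variant of positivity results of Baker [Ba2] and Yap [Y]. Feeding differences of small points into an $abc$ inequality is Looper's idea [L1, L2]. The ultraproduct argument in §5 is in the spirit of Chatzidakis–Hrushovski [CH].

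Besides standard facts, we use one theorem, valid in every characteristic.

**Baker's theorem [Ba2].** *A non-isotrivial rational map of degree at least $2$ over a one-variable function field has finitely many rational preperiodic points.*

## 2. Preliminaries

Write $\gamma$ for the genus of $K$. Write $\operatorname{ht}$ for the Weil height over $\bar K$, normalized so that $\operatorname{ht}(a)=\deg a$ for $a\in K$.

Let $\mathbb C_v$ be the completed algebraic closure of $K_v$. Define $\ell_v^*$ like $\ell_v$, but as an infimum over $\mathrm{PGL}_2(\mathbb C_v)$, and put $h^*=\sum\ell_v^*\le h$. A finite extension of $K$ multiplies $h^*$ by its degree. By the product formula, $h$ is at most $2d$ times the height of the coefficient vector of $f$. Likewise $h^*$ is at most $2d$ times that of any $\bar K$-conjugate.

**Interpolation.** The values of $f$ at $2d+1$ distinct points $x_i$ determine its coefficient vector, up to scaling, by linear equations. So $f$ is defined over any field over which all $x_i$ and $f(x_i)$ are defined. If these points are $K$-rational, Cramer's rule gives $h=O_d\big(\sum_i(\operatorname{ht}x_i+\operatorname{ht}f(x_i))\big)$.

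**Frobenius.** Suppose $q$ is a power of $\operatorname{char}k>0$ and $f\in K^q(z)$. The field $K^q$ has the same genus and gonality as $K$. A place that is good over $K^q$ is good over $K$. Marking invariants over $K^q$ with a prime, we have
$$\hat h'=\hat h/q,\qquad h'^*=h^*/q,\qquad h'\ge h/q,\qquad s'\ge s.\tag{1}$$

### Green functions

We recall standard facts from [BR, Chapters 9 and 10]. Fix $v$ and put $|\cdot|=e^{-v}$. Let $\mathbf P$ be the Berkovich line over $\mathbb C_v$, with path metric $\rho$. Let $\mu$ be the canonical measure of $f$, so $f^*\mu=d\mu$ and $f_*\mu=\mu$.

Choose a coordinate, with Gauss point $o$, normalized lift $F$, and $\ell=v(\operatorname{Res}F)$. Let $(x|y)$ be the length of $[o,x]\cap[o,y]$, and let $U_\eta=\{x:\eta\in[o,x]\}$. The function $\lambda(x)=d\log\|x\|-\log\|F(x)\|$ extends continuously to $\mathbf P$, with values in $[0,\ell]$. The Arakelov–Green function is
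$$G(x,y)=(x|y)-u(x)-u(y)+\frac{\ell}{d(d-1)},\qquad u=\sum_{j\ge0}d^{-j-1}\lambda\circ f^j .$$
In particular $0\le u\le\ell$ and
$$|G(x,y)-(x|y)|\le2\ell.\tag{2}$$
The function $G=G_v$ is independent of the coordinate. It satisfies $\int G(x,y)\,d\mu(y)=0$ and
$$G(fx,y)=\sum_{f\eta=y}\deg_\eta(f)\,G(x,\eta),\tag{3}$$
$$\sum_vG_v(x,y)=\hat h(x)+\hat h(y)\qquad(x\ne y\in\mathbb P^1(K)).\tag{4}$$

We record three consequences.

First, integrating $G$ against $\mu$ gives $u(x)-u(o)=\int_{[o,x]}\mu(U_\eta)\,d\rho(\eta)$. Hence $G$ is $1$-Lipschitz for $\rho$ in each variable, and
$$\rho(o,\eta)\,\mu(U_\eta)\le\ell.\tag{5}$$

Second, let $\alpha$ be a combination of $\mu$ and finitely many Dirac masses at type II points, of total mass $0$. Then
$$\|\alpha\|^2:=\iint G\,d\alpha\,d\alpha=\int\alpha(U_\eta)^2\,d\rho(\eta).$$
For a probability measure $\nu$ on finitely many type II points, $\|\nu-\mu\|^2=\iint G\,d\nu\,d\nu$.

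Third, the valuation of a cross-ratio is an alternating sum of four values of $G_v$, and $G_v\ge-2\ell_v^*$. So (4), applied over a finite extension, shows that a cross-ratio $a$ of distinct $x_1,\dots,x_4\in\mathbb P^1(\bar K)$ satisfies
$$\operatorname{ht}(a)\le8h^*+\sum\hat h(x_i).\tag{6}$$

Unless stated otherwise, the coordinate at $v$ is $K$-rational and has $\ell=\ell_v$. Composing with an element of $\mathrm{PGL}_2(k)$ makes any given finite set of $K$-points integral, and then $(x|y)_v=v(x-y)$. A *vertex* is a point of $\mathrm{PGL}_2(K)\cdot o$.

**Lemma 1.** *Put $c=1/(4d^4)$. If $\zeta$ is a vertex, then $f(\zeta)$ is a vertex and $G(\zeta,\zeta)\ge c\,\ell_v$.*

*Proof.* Use a $K$-rational coordinate in which $\zeta$ is the Gauss point. Let $F=(P,Q)$ be a normalized lift, so $\ell\ge\ell_v$. Choose a basis of the module of $v$-integral forms in $KP+KQ$. The two basis elements have linearly independent reductions. So $f$, followed by some element of $\mathrm{PGL}_2(K)$, has nonconstant reduction. Thus $f(\zeta)$ is a vertex.

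Let $\nu=f^*\delta_\zeta/d$. By (3), $\|\nu-\mu\|^2=G(\zeta,\zeta)/d$, so $\|\nu-\delta_\zeta\|^2\le4G(\zeta,\zeta)$. Let $\rho_0$ be the largest distance from $\zeta$ to a point of $f^{-1}(\zeta)$. Each such point has mass at least $1/d$, so $\|\nu-\delta_\zeta\|^2\ge\rho_0/d^2$.

Taking $y=\zeta$ in (3) and using $\lambda(\zeta)=0$ gives
$$\lambda(x)=\sum_{f\eta=\zeta}\deg_\eta(f)\,(x|\eta)\le d\rho_0 .$$
One of $P,Q$ has Gauss norm $1$, and $\ell$ is the sum of $\lambda$ over its $d$ roots. Therefore $\ell\le d^2\rho_0\le4d^4G(\zeta,\zeta)$. ∎

**Lemma 2.** *For distinct $x_1,x_2,x_3\in\mathbb P^1(K)$ we have $c\,h\le8h^*+2\sum\hat h(x_i)$.*

*Proof.* At each $v$, the median $\zeta$ of the three points is a vertex. In any coordinate over $\mathbb C_v$,
$$\sum_{i<j}(x_i|x_j)\ge\rho(o,\zeta)\ge G(\zeta,\zeta)-2\ell .$$
By (2) and Lemma 1, $\sum_{i<j}G_v(x_i,x_j)\ge c\ell_v-8\ell_v^*$. Sum over $v$. ∎

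## 3. Trapping small points in discs

Let $A\subset\mathbb P^1(K)$ have $r\ge2$ elements, and put $R=\lceil\log_2r\rceil$. At a place $v$, let $\bar x$ be the point of $[o,x]$ at distance $2R\ell_v$ from $o$. Put $\nu_v=\frac1r\sum_{x\in A}\delta_{\bar x}$.

**Lemma 3.** *We have*
$$\sum_v\|\nu_v-\mu_v\|^2+\frac1{r^2}\sum_v\sum_{x\ne y\in A}\big((x|y)_v-2R\ell_v\big)^+\le2\max_A\hat h+\frac{(2R+4)h}{r}.$$

*Proof.* For classical points, $(fx|fy)\ge(x|y)-2\ell$, and $(x|y)\ge\ell$ implies $\lambda(x)=\lambda(y)$. Both facts follow by applying $F$ to congruent lifts of norm $1$. Hence $(x|y)\ge2R\ell$ implies $|u(x)-u(y)|\le2^{-R}\ell$. By continuity, $|u(x)-u(\bar x)|\le\ell/r$. For $x\ne y$ it follows that
$$G(x,y)\ge G(\bar x,\bar y)+\big((x|y)-2R\ell\big)^+-2\ell/r .$$
Also $G(\bar x,\bar x)\le(2R+2)\ell$. Sum over ordered pairs and over $v$, and use (4). ∎

Next we show that $\mu$ cannot concentrate near a vertex. For a finite set $Z$ of type II points not containing $\zeta$, let $W(\zeta,Z)$ be the component of $\mathbf P\setminus Z$ containing $\zeta$.

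**Lemma 4.** *For $0<\theta<1$ there are $n\ge1$ and $\varepsilon>0$, depending only on $d$ and $\theta$, with the following property. For every bad place and every vertex $\zeta$, there is a set $Z$ with $|Z|\le n$, $\rho(\zeta,Z)\ge\varepsilon\ell$ and $\mu(W(\zeta,Z))\le\theta$.*

*Proof.* We use two ways of pulling back a set $Z$ from $f\zeta$ to $\zeta$.

The first is $Z'=f^{-1}(Z)$. It multiplies cardinality by at most $d$ and divides distances by at most $d$. Since $f$ maps $W(\zeta,Z')$ into $W(f\zeta,Z)$, it does not increase the measure.

Call a vertex $\zeta$ *narrow* if every preimage of $f\zeta$ lies within $c\ell/4$ of $\zeta$. In that case (3) and Lemma 1 give
$$G(f\zeta,f\zeta)\ge d\big(G(\zeta,\zeta)-c\ell/4\big)\ge\tfrac32G(\zeta,\zeta).\tag{7}$$

The second pullback applies when $\zeta$ is not narrow. Choose $\eta$ with $f\eta=f\zeta$ and $\rho(\zeta,\eta)>c\ell/4$. Let $z$ be the midpoint of $[\zeta,\eta]$, and let $B$ be the component of $\mathbf P\setminus\{z\}$ containing $\eta$. The image $f(B)$ is either $\mathbf P$ or a component of $\mathbf P\setminus\{fz\}$. In the first case put $Z^+=Z$. In the second put $Z^+=Z\cup\{fz\}$; the Schwarz lemma gives $\rho(fz,f\zeta)\ge\rho(z,\eta)\ge c\ell/8$.

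In both cases $W(f\zeta,Z^+)\subset f(B)$. Put $Z'=f^{-1}(Z^+)\cup\{z\}$. Then $W(\zeta,Z')$ misses $B$ and maps into $W(f\zeta,Z^+)$. So every point has at most $d-1$ preimages in $W(\zeta,Z')$, counted with multiplicity. Since $f^*\mu=d\mu$,
$$\mu(W(\zeta,Z'))\le(1-1/d)\,\mu(W(f\zeta,Z)).$$
Moreover $|Z'|\le d(|Z|+1)+1$ and $\rho(\zeta,Z')\ge\min(\rho(f\zeta,Z),c\ell/8)/d$.

Now choose positive integers $a,b$ with $(1-1/d)^a\le\theta$ and $(3/2)^bc\ge2+2/\theta$. Consider the vertices $\zeta_j=f^j\zeta$ for $0\le j<ab$.

If at least $a$ of them are not narrow, start with $Z=\emptyset$ at $f^{ab}\zeta$ and pull back to $\zeta$, using the second method whenever it applies.

Otherwise $b$ consecutive ones are narrow. By (7), Lemma 1 and (2), some $j\le ab$ has $\rho(o,f^j\zeta)\ge2\ell/\theta$. Let $z$ be the midpoint of $[o,f^j\zeta]$. Then $\rho(z,f^j\zeta)\ge\ell$, and $W(f^j\zeta,\{z\})\subset U_z$ has measure at most $\theta$ by (5). Pull $\{z\}$ back to $\zeta$.

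In both cases we use at most $ab$ pullbacks, which gives $n$ and $\varepsilon$. ∎

**Proposition 5 (trapping).** *For $M\ge1$ there are $n_M$ and $\delta>0$, depending only on $d$ and $M$, with the following property. Suppose $v$ is bad, $R\ge M$ and $\|\nu_v-\mu_v\|^2\le\delta\ell_v$. Then $A$ has at most $n_M+r/4$ classes under the equivalence relation $(x|y)_v\ge M$.*

*Proof.* Let $\zeta$ be a vertex with $\rho(o,\zeta)<M$, and take $Z$ from Lemma 4. Let $\operatorname{ret}$ be the retraction onto the tree spanned by $\zeta$ and $Z$. Put
$$\chi(x)=\max\{0,\ 1-\rho(\zeta,\operatorname{ret}x)/(\varepsilon\ell)\}.$$
This function vanishes outside $W(\zeta,Z)$, and equals $1$ on every component of $\mathbf P\setminus\{\zeta\}$ that misses $Z$. Its derivative $\chi'$ in the direction away from $o$ satisfies $\int\chi'^2d\rho\le n/(\varepsilon\ell)$. By Cauchy–Schwarz,
$$\int\chi\,d(\nu-\mu)=\int\chi'(\eta)\,(\nu-\mu)(U_\eta)\,d\rho(\eta)\le\sqrt{n\delta/\varepsilon}.$$
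So if $\delta$ is small in terms of $d$ and $\theta$, all but $2\theta r$ points of $A$ lie in $n=n(\theta)$ components of $\mathbf P\setminus\{\zeta\}$.

We apply this level by level, starting with $n_0=1$. Suppose the points retained so far fill at most $n_j$ classes for $(x|y)\ge j$, where $j<M$. Each class determines a vertex at distance $j$ from $o$. Apply the previous paragraph to these vertices with $\theta=1/(8Mn_j)$. After discarding at most $r/(4M)$ points, at most $n_{j+1}=n_j\,n(\theta)$ classes remain at level $j+1$. After $M$ steps we have discarded at most $r/4$ points. ∎

## 4. Two determinants

Let $x_1,\dots,x_r\in K$ be distinct, and put $V=\prod_{i<j}(x_i-x_j)$.

Fix a place $v$ with uniformizer $\pi\in K$. In the chosen coordinate at $v$, write the points as $x_i=\sum_{j\ge0}a_{ij}\pi^j$ with $a_{ij}\in k$. A *cluster* of level $j\ge1$ is a class of at least two of the points modulo $\pi^j$. Clusters of different levels count as different. Summing over all clusters $C$, put
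$$V_v=\sum_{i<j}(x_i|x_j)_v=\sum_C\binom{|C|}2,\qquad b_v=\sum_C(|C|-1).$$

To add up the contributions of nested clusters, introduce a variable $T_C$ for each cluster. Let $\Pi_{ij}$ be a product with one factor for each level $1,\dots,j$. The factor is $T_C$ if $x_i$ lies in a cluster $C$ of that level, and is $\pi$ otherwise. Then
$$\tilde x_i=\sum_ja_{ij}\Pi_{ij}$$
is a restricted power series with integral coefficients, and it specializes to $x_i$ when every $T_C=\pi$. The series $\tilde x_i$ with $x_i\in C$ are congruent modulo $T_C$. The same holds for $\sum_jc_ja_{ij}\Pi_{ij}$, for any integral multipliers $c_j$ independent of $i$.

**Divisibility principle.** Consider a determinant whose rows are indexed by the points, and whose columns are the values of a set of monomials closed under division. Suppose certain of the variables have congruent values modulo $T_C$ on the rows in $C$. Then the determinant is divisible by $T_C^e$, where $e$ is the sum of the $|C|$ smallest degrees of the monomials in those variables.

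Indeed, translating the variables is a unipotent column operation, so we may assume that these values are divisible by $T_C$. Now expand along the rows in $C$. Divisibilities by powers of distinct variables multiply, so the contributions of all clusters add.

**Proposition 6.** *Let $r=2m\ge4$, and let $\Delta\in\Omega_{K/k}^{\otimes(m-1)}$ be the determinant with rows*
$$(1,\ x_i,\ \dots,\ x_i^m,\ dx_i,\ x_i\,dx_i,\ \dots,\ x_i^{m-2}dx_i).$$
*If $\Delta\ne0$, then*
$$\frac14\sum_{v\text{ bad}}b_v\le(m-1)(2\gamma-2+s)+\frac1{2(r-1)}\sum_{v\text{ bad}}V_v+\sum_{v\text{ good}}V_v .$$

*Proof.* Up to sign, $\Theta=\Delta^{r-1}/V^m$ is invariant under $\mathrm{PGL}_2(K)$. This is a formal identity in the $x_i$ and $dx_i$, which we check on generators.

- Translation by an element of $K$ acts unipotently on the columns and fixes $V$.
- Scaling by $a\in K^\times$ acts triangularly. It multiplies $\Delta$ by $a^{m^2}$ and $V$ by $a^{m(r-1)}$.
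- Inversion multiplies $\Delta$ by $\pm\prod x_i^{-m}$ and $V$ by $\pm\prod x_i^{-(r-1)}$.

So we may compute $v(\Theta)$ in the chosen coordinate at $v$. There $v(\Delta)\ge0$, and hence $v(\Theta)/(r-1)\ge-V_v$. We use this bound at good places.

At a bad place, replace $dx_i$ by $y_i=\pi\,dx_i/d\pi=\sum_jj\,a_{ij}\pi^j$. This raises the valuation of the determinant by $m-1$. Apply the divisibility principle to $\tilde x_i$ and $\tilde y_i=\sum_jj\,a_{ij}\Pi_{ij}$. There is one column of total degree $0$, and there are at most two of each positive degree. So the $j$ smallest degrees have sum at least
$$\lfloor j^2/4\rfloor\ge\tfrac12\tbinom j2+\tfrac14(j-1).$$
Thus $v(\Delta)\ge-(m-1)+V_v/2+b_v/4$. Since $\frac m{r-1}=\frac12+\frac1{2(r-1)}$, we get
$$\frac{v(\Theta)}{r-1}\ge-(m-1)+\frac{b_v}4-\frac{V_v}{2(r-1)} .$$
Finally, $\sum_vv(\Theta)=(r-1)(m-1)(2\gamma-2)$. ∎

For the second determinant, suppose $K/k(t)$ is separable of degree $D$, with Galois closure $L$. Let $\tau:K\to L$ be a $k(t)$-embedding other than the inclusion. For a place $w$ of $L$, write $w|_K=ev$ and $w\circ\tau=e'v'$. Put $\iota_w=w(\tau\pi-\pi)$ if $v=v'$, where $\pi$ is the uniformizer at $v$, and put $\iota_w=0$ otherwise. Define
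$$I(\tau)=\frac1{[L:K]}\sum_w\iota_w .$$
The local different at $v$ is generated by the product of $\pi-\tau\pi$ over those $\tau$ with $v'=v$. So the Riemann–Hurwitz formula reads
$$\sum_{\tau\ne\mathrm{id}}I(\tau)=2\gamma-2+2D.\tag{8}$$

**Proposition 7.** *Let $r=n^2\ge4$, and suppose $\hat h(x_i)\le h/r$ for all $i$. Let $\Delta$ be the determinant with rows $\big(x_i^a(\tau x_i)^b\big)_{0\le a,b<n}$. If $\Delta\ne0$, then*
$$I(\tau)\le s+O\Big(\frac{h\log n}n\Big),$$
*with an absolute implied constant.*

*Proof.* Checking generators as before, $\Theta=\Delta^{n+1}/(V\cdot\tau V)$ is invariant up to sign under independent Möbius transformations of the $x_i$ and of the $\tau x_i$. At $w$ we use the chosen coordinate at $v$ for the $x_i$, and the $\tau$-image of the chosen coordinate at $v'$ for the $\tau x_i$.

The $j$ smallest degrees of the columns in one variable have sum $\beta(j)=\sum_{0\le i<j}\lfloor i/n\rfloor$. This is nonnegative and at least $\binom j2/n-j$. Put $B_v=\sum_C\beta(|C|)$. Treating the levels up to $2R\ell_v$ and the higher levels separately, we get
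$$\frac{V_v}{n+1}-B_v\le\Lambda_v:=2R\ell_vr+\sum_{i<j}\big((x_i|x_j)_v-2R\ell_v\big)^+ .$$
By Lemma 3, $\sum_v\Lambda_v=O(hr\log r)$.

In the span of the monomials $x^ay^b$, the multiples of $(x-y)^j$ form a subspace of dimension $(n-j)^2$. Choose a basis adapted to this filtration. It shows that if the two variables are congruent modulo some element in every row, then the determinant is divisible by the $\kappa$-th power of that element, where
$$\kappa=\sum_{j=1}^{n-1}(n-j)^2\ge n^3/8 .$$

There are three cases.

- *$v\ne v'$.* Use independent cluster variables for $v$ and $v'$. The divisibility principle gives $w(\Delta)\ge eB_v+e'B_{v'}$.
- *$v=v'$ is good.* Then $w(\tau x_i-x_i)\ge\iota_w$, so $w(\Delta)\ge\kappa\iota_w$. Here $\Lambda_v=V_v$.
- *$v=v'$ is bad.* Then $e=e'$. Write $\tau\pi=(1+\vartheta)\pi$, so $w(\vartheta)=\iota_w-e\ge0$. With one more variable $T$, put $\tilde y_i=\sum_j(1+T)^ja_{ij}\Pi_{ij}$. Then $\tilde y_i\equiv\tilde x_i\pmod T$, so the determinant in $(\tilde x_i,\tilde y_i)$ is divisible by $T^\kappa\prod_CT_C^{2\beta(|C|)}$. Setting $T=\vartheta$ and $T_C=\pi$ gives $w(\Delta)\ge\kappa(\iota_w-e)+2eB_v$.

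In every case,
$$\frac{w(\Theta)}{n+1}\ge\kappa\big(\iota_w-e\,\mathbf 1_{v\text{ bad}}\big)-e\Lambda_v-e'\Lambda_{v'} .$$
The product formula now gives $\kappa(I(\tau)-s)\le2\sum_v\Lambda_v$. ∎

## 5. Bounding the genus

First suppose $h=0$. The set $\{\hat h=0\}$ is stable under $f$, and by (6) its cross-ratios are constant. If it had $2d+1$ rational points, we could move three of them to $0,1,\infty$, and interpolation would give $f\in k(z)$. So Theorem A holds when $h=0$.

We prove the rest by induction on $D$, for all $d$ at once. Assume the theorem for gonality less than $D$; this is vacuous if $D=1$.

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits, $O(\cdot)$ and $o(\cdot)$ are taken along it, and assertions about a sequence are meant for almost all indices. We omit the index.

An *offending sequence* is a sequence $(k,K,f,X)$ in which $K$ has gonality at most $D$, $f$ has degree $d$, $X\subset\mathbb P^1(K)$ is finite, and
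$$h>0,\qquad|X|\to\infty,\qquad\hat h(x)\le h/|X|\ \text{ for all }x\in X .$$
We must show that none exists. An offending sequence remains offending after conjugating over $K$, or after shrinking $X$ while keeping $|X|\to\infty$. By (1), it also remains offending after replacing $K$ by $K^q$, if $f$ and $X$ are defined over $K^q$. Lemma 2 shows that every offending sequence satisfies
$$h\le9h^*/c.\tag{9}$$

**Proposition 8.** *Every offending sequence satisfies $\gamma\le Ds+o(h)$.*

*Proof.* By induction the gonality is exactly $D$. Choose $t$ with $[K:k(t)]=D$. This extension is separable, since otherwise $t$ would be a $p$-th power in $K$ and the gonality would be smaller. By (8), it suffices to prove $I(\tau)\le s+o(h)$ for each $\tau\ne\mathrm{id}$.

Suppose this fails for some $\tau$. For a large fixed $n$, all the determinants of Proposition 7 then vanish. So there is a nonzero $P\in L[x,y]$, of degree less than $n$ in each variable, such that
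$$P(x,\tau x)=0\quad\text{for all }x\in K\text{ with }\hat h(x)\le h/n^2.\tag{10}$$
We will use this relation to descend to a field of smaller gonality.

Extend $\tau$ to $L$. Let $\Gamma$ be the group generated by $\tau$ and $\operatorname{Gal}(L/K)$, and let $E$ be its fixed field. Then $k(t)\subset E\subsetneq K$.

Denote ultraproducts by a star, and let $\Omega$ be the ultraproduct of the fields $\bar K$. Put
$$\Omega_0=\{a\in\Omega:\operatorname{ht}(a)=o(h)\},\qquad\Sigma=\{x\in\mathbb P^1({}^*K):\hat h(x)=o(h)\}.$$
Then $\Omega_0$ is an algebraically closed subfield of $\Omega$. The set $\Sigma$ is infinite and stable under $f$. We will show that
$$f\text{ is conjugate over }\Omega\text{ to a map in }\Omega_0(z).\tag{11}$$
This gives $h^*=o(h)$, contradicting (9).

*Step 1: an invariant curve.* Regard $\Sigma$ as a set of ${}^*E$-points of the Weil restriction of $\mathbb P^1$ from ${}^*K$ to ${}^*E$. Over $\Omega$ this variety is a product of lines, with coordinates $x_\sigma$ indexed by the cosets $\sigma\operatorname{Gal}(L/K)$ in $\Gamma$. A point $x\in\Sigma$ has coordinates $x_\sigma=\sigma x$. The map $f$ induces a finite endomorphism of the Weil restriction, defined over ${}^*E$.

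Consider a positive-dimensional component of the Zariski closure of $\Sigma$. Its rational points are dense, so it is geometrically integral. Each $x_\sigma$ is nonconstant on it, because $\sigma$ is injective. Applying $\sigma$ to (10) shows that $x_\sigma$ and $x_{\sigma\tau}$ are algebraically dependent on it, for every $\sigma\in\Gamma$. By the definition of $\Gamma$, all the coordinates are then algebraic over any one of them. So the component is a curve.

The endomorphism maps this finite, nonempty set of curves to itself. Hence one of the curves is periodic, say of period $b$.

After a finite purely inseparable extension, this curve has a smooth projective model $Y$. We may take the extension to be ${}^*E'$, where $E'=E^{1/q}$ for a fixed $q$, with $q=1$ if $\Omega$ has characteristic $0$. The field $E'$ has gonality less than $D$. We obtain:

- an endomorphism $\varphi$ of $Y$ over ${}^*E'$;
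- a nonconstant map $\operatorname{pr}:Y_\Omega\to\mathbb P^1_\Omega$ with $\operatorname{pr}\circ\varphi=f^b\circ\operatorname{pr}$, so that $\deg\varphi=d^b$;
- an infinite set $\Sigma_Y\subset Y({}^*E')$ with $\operatorname{pr}(\Sigma_Y)\subset\Sigma$.

The curve and the two maps involve finitely many coefficients. They therefore come from curves and maps of fixed degrees at almost every index. Heights normalized relative to $E'$ and to $K$ differ by a fixed factor.

*Step 2: the induction hypothesis.* Let $\psi\in{}^*E'(z)$ have degree at least $2$. Suppose infinitely many points of $\mathbb P^1({}^*E')$ have $\hat h_\psi=o(h)$. Theorem A over $E'$ forces $h(\psi)=o(h)$. By (6), it follows that
$$\text{all cross-ratios of points of }\mathbb P^1(\Omega)\text{ with }\hat h_\psi=o(h)\text{ lie in }\Omega_0.\tag{12}$$

*Step 3: the genus of $Y$.* If $Y$ has genus at least $2$, then $\varphi$ is purely inseparable by Riemann–Hurwitz, and hence so is $f$. Then $f$ has $d+1$ distinct fixed points. Moving three of them to $0,1,\infty$ turns $f$ into $z^d$, which proves (11).

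In the remaining cases we claim that $Y_\Omega$ has a model over $\Omega_0$ in which infinitely many $\varphi$-preperiodic points are rational.

If $Y$ has genus $0$, then $Y\cong\mathbb P^1$ over ${}^*E'$, and $\hat h_f\circ\operatorname{pr}=\deg(\operatorname{pr})\,\hat h_\varphi$. So (12) applies to $\psi=\varphi$. Move three points of $\Sigma_Y$ to $0,1,\infty$. All the infinitely many preperiodic points of $\varphi$ then lie in $\mathbb P^1(\Omega_0)$.

If $Y$ has genus $1$, choose a fixed point $y_0\in Y(\Omega)$ of $\varphi$. With origin $y_0$, the map $\varphi$ is an isogeny of degree $d^b$. Tate's limit formula gives
$$\hat h_f(\operatorname{pr}y)=\deg(\operatorname{pr})\,\hat h_{\rm NT}(y-y_0),$$
where $\hat h_{\rm NT}$ is the Néron–Tate height attached to the origin. So differences of points of $\Sigma_Y$ have Néron–Tate height $o(h)$.

Now take a point of $\Sigma_Y$ as origin, and choose a Weierstrass equation over ${}^*E'$. Let $\psi$ be the degree $4$ map induced by doubling on the $x$-coordinate. Then (12) applies to $\psi$. So the cross-ratios of $x$-coordinates of torsion points lie in $\Omega_0$.

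This implies $j(Y)\in\Omega_0$. In characteristic other than $2$, use the $2$-torsion. In characteristic $2$ with $j\ne0$, use the model $y^2+xy=x^3+1/j$ over $\Omega$. Its $2$-torsion has $x=0,\infty$, and its nonzero $3$-torsion has $x^4+x^3+1/j=0$. The ratios of these four roots lie in $\Omega_0$, and their sum is $1$. So the roots, and hence $j$, lie in $\Omega_0$.

Thus $(Y,y_0)$ has a model over $\Omega_0$. Its torsion points are $\Omega_0$-rational and $\varphi$-preperiodic. This proves the claim.

*Step 4: Baker's theorem.* In this model, $\operatorname{pr}$ and $f$ are defined over a finitely generated extension $\Omega_1$ of $\Omega_0$. So $f$ has infinitely many preperiodic points in $\mathbb P^1(\Omega_1)$. Move three of them to $0,1,\infty$.

Suppose some ratio $a_1$ of coefficients of $f$ is not in $\Omega_0$. Extend it to a transcendence basis $a_1,\dots,a_l$ of $\Omega_1/\Omega_0$, and let $k_1$ be the algebraic closure of $\Omega_0(a_2,\dots,a_l)$. By Baker's theorem over $k_1\Omega_1$, the map $f$ is conjugate to a map over $k_1$. All preperiodic points of that map are $k_1$-rational. Since $0,1,\infty$ are preperiodic for $f$, the conjugation is also defined over $k_1$. Hence $a_1\in k_1$, which is false. This proves (11). ∎

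## 6. Proof of Theorem A

Suppose an offending sequence exists. For distinct $y,y'\in\mathbb P^1(K)$, put
$$J(y,y')=\sum_{v\text{ good}}(y|y')_v=\sum_{v\text{ good}}G_v(y,y').$$

**Lemma 9.** *In any offending sequence we can shrink $X$, keeping $|X|\to\infty$, so that the sets $\{x,fx\}$ for $x\in X$ are pairwise disjoint, and $J(y,y')=o(h)$ uniformly for $y,y'$ in different sets.*

*Proof.* Let $N=|X|$. By Lemma 3 for $X\cup f(X)$, the sum of $J$ over all pairs in that set is $O(hN\log N)$. So only $O(N^{3/2}\log N)$ pairs have $J>h/\sqrt N$.

Join $x,x'\in X$ if the sets $\{x,fx\}$ and $\{x',fx'\}$ meet, or if such a pair has one member in each. Every point belongs to at most $d+1$ of these sets, so the graph has $o(N^2)$ edges. By Turán's theorem it has an independent set whose size tends to infinity. ∎

After applying Lemma 9, call two points *unrelated* if they lie in different sets $\{x,fx\}$. Move three points of $X$ to $0,1,\infty$. Let $X'$ be the rest of $X$, and put $S=X'\cup f(X')\subset K\setminus\{0,1\}$.

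**Proposition 10.** *There is an offending sequence with $h+\gamma=O(s)$.*

*Proof.* Since $h>0$, interpolation shows that $S\not\subset k$. In characteristic $p$, let $q$ be the largest power of $p$ with $S\subset K^q$. By interpolation $f\in K^q(z)$, and we replace $K$ by $K^q$. This preserves the conclusion of Lemma 9, because $J'\le J/q$ and $h'\ge h/q$. In every characteristic we may therefore assume that some $y_0\in S$ has $dy_0\ne0$.

Let $a$ be a cross-ratio of four pairwise unrelated points. It takes the values $0,1,\infty$ at no more than $s+o(h)$ places. If $da\ne0$, then Riemann–Hurwitz (that is, the Mason–Stothers inequality) and Proposition 8 give
$$\operatorname{ht}(a)\le2\gamma-2+s+o(h)\le O(s)+o(h).$$
This applies to $a=y_0$. If $y\in S$ is unrelated to $y_0$, it also applies to at least one of $y$ and $y/y_0$. Hence $\operatorname{ht}(y)\le O(s)+o(h)$ for all such $y$.

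Interpolation now gives $h\le O(s)+o(h)$, so $h=O(s)$. Proposition 8 then gives $\gamma=O(s)$. ∎

**Proposition 11.** *Suppose an offending sequence satisfies $h+\gamma\le C_0s$ for a constant $C_0$. Then $\operatorname{char}k=p>0$. Moreover, after conjugating and shrinking $X$ with $|X|\to\infty$, both $f$ and $X$ are defined over $K^p$.*

*Proof.* Apply Lemma 9 and define $X'$ and $S$ as above. Fix an integer $M>48C_0+16$, and take $n_M$ and $\delta$ from Proposition 5. Fix $r=2m\ge4$ so large that
$$R\ge M,\qquad n_M\le r/4,\qquad\frac{(2R+6)C_0}{r\delta}\le\frac12 .$$

*The determinant vanishes.* Let $A$ be any $r$-element subset of $S$. Its points have $\hat h\le dh/|X|\le h/r$. By Lemma 3, at most $(2R+6)h/(r\delta)\le s/2$ bad places have $\|\nu_v-\mu_v\|^2>\delta\ell_v$.

At each of the other bad places, Proposition 5 shows that $A$ has at most $r/2$ classes at every level $j\le M$. So $b_v\ge Mr/2$ there, and
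$$\frac14\sum_{v\text{ bad}}b_v\ge\frac{Mrs}{16}.$$

By (2) and (4), every pair in $A$ has $\sum_v(x|y)_v\le3h$. At most $r/2$ pairs in $A$ are related. Hence
$$\frac1{2(r-1)}\sum_{v\text{ bad}}V_v\le\frac{3rh}4,\qquad\sum_{v\text{ good}}V_v\le\frac{3rh}2+o(h).$$
So the right side in Proposition 6 is at most $r(\gamma+s+3h)\le(3C_0+1)rs$. This is less than $Mrs/16$. Therefore $\Delta=0$ for every $A$.

*A differential equation.* Let $\partial$ be a nonzero $k$-derivation of $K$. The matrix of Proposition 6, with one row for each point of $S$, has rank less than $r$. So there are $P,Q\in K[z]$ of degree at most $m$, not both zero, with
$$Q(y)\,\partial y=P(y)\qquad\text{for all }y\in S .$$
Since $|S|>m$, we have $Q\ne0$. Put $\Phi=P/Q$. Discard the at most $m$ points $x\in X'$ for which $Q$ vanishes at $x$ or $fx$. For the remaining $x$, both $x$ and $fx$ solve $\partial y=\Phi(y)$.

Let $f^\partial$ be the derivative of $f$ under the extension of $\partial$ to $K(z)$ with $\partial z=0$. By the chain rule,
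$$\Phi\circ f=f^\partial+f'\,\Phi\tag{13}$$
at every remaining $x$. Both sides have bounded degree and $|X'|\to\infty$, so (13) is an identity.

*The equation is a Riccati equation.* Let $\mathcal P$ be the polar divisor of the vector field $\Phi(z)\,d/dz$ on $\mathbb P^1$. Read (13) as an identity of rational sections of $f^*T_{\mathbb P^1}$. The left side has polar divisor $f^*\mathcal P$. On the right, $f^\partial$ is a regular section and the tangent map of $f$ is regular. So $f^*\mathcal P\le\mathcal P$. Since $d\ge2$, this forces $\mathcal P=0$. Thus $\Phi=a_2z^2+a_1z+a_0$.

For distinct solutions $y,y'$ we have
$$\frac{\partial(y-y')}{y-y'}=a_2(y+y')+a_1 .$$
So $\partial$ kills every cross-ratio of solutions. Move three of the remaining points to $0,1,\infty$. All the remaining points and their images are then defined over $\ker\partial$. By interpolation, so is $f$.

In characteristic $0$ we have $\ker\partial=k$, which contradicts $h>0$. In characteristic $p$ we have $\ker\partial=K^p$. ∎

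**End of the proof.** By Proposition 10, take an offending sequence with $h+\gamma\le C_0s$. Proposition 11 produces an offending sequence over $K^p$.

Suppose we have reached an offending sequence over $K^{p^j}$ in this way, with invariants $h_j$ and $s_j$. By (1), and by (9) for that sequence,
$$s\le s_j\le h_j\le\frac{9h^*}{c\,p^j}\le\frac{9C_0}{c\,2^j}\,s.\tag{14}$$
The genus is unchanged, so $h_j+\gamma=O(s_j)$ and Proposition 11 applies again. Hence (14) holds for every fixed $j$. Since $s\ge1$, this is impossible once $2^j>9C_0/c$.

So no offending sequence exists. This completes the induction and proves Theorem A. ∎
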